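\documentclass[reqno, 11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\dd}{\,d}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Imm}{Im}

\title[Backscattering and fixed angle scattering]{Recovery of a Potential from the Reflected Part of the Scattering Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P25, 35R30, 81U40, 47A40, 35J10}

\begin{document}

\begin{abstract}
We consider two classical inverse problems for $-\Delta+V$ in $\R^d$, $d\geq 2$, with $V$ supported in a ball: recovering $V$ from backscattering, and recovering it from the scattering of waves with a single incident direction.

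For both problems we prove global uniqueness and Lipschitz stability outside an exceptional set of infinite codimension. A generic smooth potential shares its data with no other potential of the class, near or far. We also give an explicit dense family of potentials that are determined by their data.

For every compactly supported potential in the Wiener algebra, we show that backscattering determines the convex hull of the support. In particular, only the zero potential has vanishing backscattering.

The proofs use the Born series in the Wiener algebra and a Wiener--Hopf obstruction at the boundary of the ball.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main result}
Let $d\geq2$ and let $V$ be a real, bounded, compactly supported potential on $\R^d$. Write $G_\lambda=(-\Delta-\lambda^2)^{-1}$ for $\Imm\lambda>0$, and use the same symbol for the boundary values at real $\lambda\ne0$. The scattering amplitude is
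\begin{equation}\label{amp}
a_V(\lambda,\theta,\omega)=\int e^{-i\lambda\omega\cdot x}\,V(x)\,\big[(I+G_\lambda V)^{-1}e^{i\lambda\theta\cdot}\big](x)\dd x,\qquad \theta,\omega\in S^{d-1}.
\end{equation}
Up to an explicit factor, it is the kernel of $S-I$ at energy $\lambda^2$, where $S$ is the scattering operator. It depends on $2d-1$ variables, while $V$ depends on $d$. There are two standard ways of keeping only $d$ of them:
\begin{itemize}
\item[(B)] the \emph{backscattering data} $a_V(\lambda,-\omega,\omega)$, $\lambda>0$, $\omega\in S^{d-1}$;
\item[(F)] the \emph{fixed angle data} $a_V(\lambda,\theta_0,\omega)$, $\lambda>0$, $\omega\in S^{d-1}$, for one fixed $\theta_0\in S^{d-1}$.
\end{itemize}
In either case, any open interval of values of $\lambda$ determines the rest by analytic continuation.

We index the data by the momentum transfer $\xi=\lambda(\omega-\theta)$. Let $\theta(\xi)=-\xi/|\xi|$ in case (B) and $\theta(\xi)=\theta_0$ in case (F). When $\xi\cdot\theta(\xi)\neq0$, put
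\begin{equation}\label{param}
\lambda(\xi)=-\frac{|\xi|^2}{2\,\xi\cdot\theta(\xi)},\qquad \omega(\xi)=\theta(\xi)-2\,\frac{\xi\cdot\theta(\xi)}{|\xi|^2}\,\xi,
\end{equation}
$$
\mc A(V)(\xi)=a_V\big(\lambda(\xi),\theta(\xi),\omega(\xi)\big).
$$
Thus $\omega(\xi)$ is the reflection of $\theta(\xi)$ in $\xi^\perp$, and $|\lambda(\xi)|\geq|\xi|/2$. Negative values of $\lambda$ carry no additional information, since $a_V(-\lambda,\theta,\omega)=\ov{a_V(\lambda,\theta,\omega)}$.

Let $A$ be the Wiener algebra, with norm $\|f\|=(2\pi)^{-d}\int|\widehat f(\xi)|\dd\xi$. It contains $H^s$ for $s>d/2$. Fix a ball $\Omega=\{|x|<R\}$ and let
$$
E=\{V\in A \mid V \text{ is real-valued},\ \supp V\subset\ov\Omega\}.
$$
Throughout, $C_0=C_0(d,R)$ is the constant of Lemma \ref{resolvent}.

\begin{definition}
Fix one of (B) and (F). A potential $V\in E$ is \emph{determined} if no other element of $E$ has the same data. It is \emph{stably determined} if, in addition, for all $M>\|V\|$ and $\Lambda\geq20C_0M$ there is a constant $C$ such that
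\begin{equation}\label{stab}
\|V-V'\|\leq C\int_{|\xi|>\Lambda}|\mc A(V)-\mc A(V')|\dd\xi\qquad\text{for all } V'\in E,\ \|V'\|\leq M.
\end{equation}
\end{definition}

\begin{theorem}\label{main}
For each of (B) and (F), the potentials that are not stably determined form
\begin{itemize}
\item[(a)] a meagre subset of every Fr\'echet space $X$ that is continuously and densely embedded in $E$, for instance $X=E$ or $X=E\cap C^\infty$;
\item[(b)] a null set for every Gaussian measure on $E$ with full support.
\end{itemize}
In case (B), a determined potential is also distinguished by its data from every other real compactly supported element of $A$, whatever its support.
\end{theorem}

The second main result has no exceptional set. If $\eta\in\C^d$ and $\eta\cdot\eta\notin\R$, let $\lambda$ be the square root of $\eta\cdot\eta$ with $\Imm\lambda>0$, and put
$$
\beta_V(\eta)=a_V(\lambda,-\eta/\lambda,\eta/\lambda).
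$$
This function is obtained from the backscattering data by analytic continuation.

\begin{theorem}\label{hull}
Let $V\in A$ be real-valued, compactly supported and not identically zero. Then for every $\nu\in S^{d-1}$
\begin{equation}\label{hullformula}
\max_{x\in\supp V}x\cdot\nu=\lim_{\tau\to\infty}\frac1{2\tau}\log\int_{|\xi\cdot\nu|>\tau^{-1/2}}|\beta_V(\xi+i\tau\nu)|\dd\xi .
\end{equation}
Hence the backscattering data determine the convex hull of the support, and they cannot vanish identically on any interval of energies.
\end{theorem}

\noindent{\bfseries Interpretation.} To first order, a potential acts on plane waves as a superposition of mirrors. Those parallel to $\xi^\perp$ reflect with amplitude $\widehat V(\xi)$, whatever the incident direction. So in the Born approximation one incident direction for each $\xi$ is enough to recover $V$. Theorem \ref{main} says that this remains true after all multiple reflections are summed, for almost all potentials of any size. Theorem \ref{hull} says that multiple reflections can never cancel the echo of the first one.

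\subsection{Overview and history of the problem}
Our starting point is Beceanu's description \cite{bec} of the wave operators and the scattering operator in $\R^3$, which builds on Yajima's work \cite{yaj}. There $S$ is written as an integrable combination of isometries. At first order these are reflections, weighted by the one-dimensional Fourier transform of $s\widehat V(s\omega)$ in $s$; this weight is the Born approximation of the data (B). Beceanu and Schlag \cite{becsch} later corrected the structure formula for the wave operators, under stronger decay assumptions. We study the converse question of whether the reflected waves determine $V$. We keep the organization of the Born series by reflections and its estimation in an algebra of Wiener type, but no result of \cite{bec,becsch} is used.

The full amplitude determines $V$ through its high-energy limit. For the data (B) and (F), uniqueness is a long-standing problem even when $V\in C_c^\infty$. The closest results known to us are the following.
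\begin{itemize}
\item[1.] Small potentials can be recovered by inverting the Born series, an approach going back to Prosser \cite{pro}.
\item[2.] Eskin and Ralston \cite{er3,er2} proved that the backscattering map is analytic and Fredholm, and locally invertible near generic potentials. For compactly supported potentials see also Melrose--Uhlmann \cite{meluhl} and Lagergren \cite{lag}.
\item[3.] Stefanov \cite{ste} proved, for both (B) and (F), local uniqueness near generic potentials and uniqueness for a generic set of \emph{pairs} $(V,V')$.
\item[4.] Rakesh and Uhlmann \cite{rakuhl} proved uniqueness for (B) when the angular derivatives of $V-V'$ are controlled by $V-V'$ itself.
\item[5.] Vanishing data (F) imply $V=0$, by Bayliss, Li and Morawetz \cite{blm}. Rakesh and Salo \cite{raksal1,raksal2} proved uniqueness from two opposite incident directions, and from one direction under symmetry or control assumptions.
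\end{itemize}
Complete solutions have been claimed, see \cite{ramm}, but the later papers \cite{rakuhl,raksal1} treat the problems as open.

The results in 2.\ and 3.\ leave room for every potential to have a distant twin with the same data, because the pairs of twins could form a nowhere dense set, such as a graph. Theorem \ref{main} excludes this. As far as we are aware, it was also unknown whether a nonzero $C_c^\infty$ potential can have vanishing backscattering; see the discussion in \cite{rakuhl}. Theorem \ref{hull} answers that question.

The new ingredient in Theorem \ref{main} is an obstruction to deforming a pair of twins $V$ and $V+p$. Suppose that $V$ is changed by a narrow bump $h$ near a point $x_0\in\partial\Omega$. To keep the same data, the twin must change by $h$ plus a correction. To leading order the correction is $\sigma(D)h$, up to sign, where $\sigma$ is given by the integrals of $p$ along rays reflected at $x_0$.

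The correction must be supported in $\ov\Omega$. This forces its Fourier transform to be holomorphic in the normal frequency. But $\sigma$ vanishes for the rays that do not enter $\Omega$, so it vanishes identically. For a suitable $x_0$ this contradicts $p\neq0$. Since $h$ ranges over spaces of arbitrarily large dimension, twins can occur only in infinite codimension.

Several tools are classical. Truncating the Green's function is Vainikko's device \cite{vai}. The link between half-space support and holomorphy underlies the Wiener--Hopf method \cite{esk}. The dimension count is in the spirit of Smale \cite{sma}. Reading a support function from the growth of complex exponentials is the principle of Ikehata's enclosure method \cite{ike}.

\subsection{Further research directions}
We do not prove that every potential is determined. The exceptional set in Theorem \ref{main} may well be empty, and that question remains open.

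In case (F) we compare only potentials supported in the same ball. An analogue of Theorem \ref{hull} would remove this restriction. It would also be natural to work in the scaling-critical class of \cite{bec}, where the boundary argument is no longer available.

\subsection{Extensions and applications. Families and explicit examples}
The precise meaning of infinite codimension is that a generic family with finitely many parameters avoids the exceptional set altogether.

\begin{theorem}\label{families}
Fix (B) or (F), an integer $k\geq0$ and a Lipschitz map $\phi:[0,1]^k\to E$. The set of $V\in E$ such that $V+\phi(t)$ fails to be stably determined for some $t\in[0,1]^k$ has properties (a) and (b) of Theorem \ref{main}.
\end{theorem}

Under an a priori bound, the good set is open.

\begin{corollary}\label{opendense}
Fix (B) or (F), $M>0$ and $\Lambda\geq20C_0M$. Then \eqref{stab} holds, with a locally bounded constant, for all $V$ in an open dense subset of $\{V\in E\mid\|V\|<M\}$.
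\end{corollary}

\noindent{\bfseries Explicit examples.} Let $\varphi\not\equiv0$ be a real $C^\infty$ function supported in the unit ball. Let $(x_j)_{j\geq2}$ be a sequence in $\partial\Omega$ that visits each point of a countable dense subset of $\partial\Omega$ infinitely often. Put
\begin{equation}\label{screen}
U=\sum_{j\geq2}\frac{h_j}{j!},\qquad h_j(x)=\varphi\Big(\frac{x-x_j}{\eps_j}+\frac{2x_j}R\Big),\qquad \eps_j=2^{-j^3}R.
\end{equation}
All the $h_j$ belong to $E$ and have the same norm, so $U\in E$.

\begin{theorem}\label{explicit}
Let $V_0\in E$ with $\nabla V_0\in A$, and let $c\in\R\setminus\{0\}$. Then $V_0+cU$ is determined, both by (B) and by (F).
\end{theorem}

Thus one fixed, arbitrarily small perturbation turns every smooth potential into a determined one.

\section{Proof of the statements}
\subsection{Notations}
We write $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\dd x$. From now on, integrals and convolutions in frequency variables are taken with respect to $(2\pi)^{-d}d\xi$. Then
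$$
\|f\|=\|\widehat f\|_{L^1},\qquad \|fg\|\leq\|f\|\,\|g\|,\qquad \|f\|_{L^\infty}\leq\|f\|.
$$
We put $\|u\|_{>r}=\int_{|\xi|>r}|u|\dd\xi$. The space $L^1(\{|\xi|>\Lambda\})$, regarded as a real Banach space, is denoted by $F_\Lambda$. The space $E$ is separable, and dilation followed by mollification shows that $E\cap C^\infty$ is dense in it.

We use the following standard facts \cite{yaf}. Let $V$ be real, bounded and supported in $\ov\Omega$. Then $I+G_\lambda V$ is invertible on $L^2(\Omega)$ for all $\lambda\neq0$ with $\Imm\lambda\geq0$, except at finitely many points of the imaginary axis. Away from these points, \eqref{amp} is holomorphic in $\Imm\lambda>0$, continuous up to $\R\setminus\{0\}$, and entire in $\theta,\omega\in\C^d$.

Consequently the data on an interval determine the data for all such $\lambda$. They also determine the data for all $\omega$ in the quadric $\{\omega\in\C^d\mid\omega\cdot\omega=1\}$, because the real sphere is a set of uniqueness for holomorphic functions on this connected manifold.

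\subsection{Preliminary lemmas}
Fix $\chi\in C_c^\infty(\R^d)$ equal to $1$ for $|x|\leq2R$. Let $r_\lambda$ be the Fourier transform of $\chi$ times the convolution kernel of $G_\lambda$. If $f$ is supported in $\ov\Omega$, then $G_\lambda f=r_\lambda(D)f$ on $\ov\Omega$.

\begin{lemma}\label{resolvent}
There is a constant $C_0$ such that
\begin{equation}\label{rbound}
|r_\lambda(\zeta)|\leq C_0/|\lambda|\qquad\text{for all }\zeta\in\R^d,\ \Imm\lambda\geq0,\ \lambda\neq0.
\end{equation}
Moreover, for $p\in E$ and $\theta\in S^{d-1}$, uniformly in $x\in\ov\Omega$,
\begin{equation}\label{eikonal}
\lim_{\lambda\to\pm\infty}\lambda\, e^{-i\lambda\theta\cdot x}\,G_\lambda\big(p\,e^{i\lambda\theta\cdot}\big)(x)=\frac i2\int_0^\infty p(x-t\theta)\dd t.
\end{equation}
\end{lemma}

\begin{proof}
For $\Imm\lambda>0$ we have $\lambda G_\lambda=i\int_0^\infty e^{i\lambda t}\cos(t|D|)\dd t$. Therefore
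\begin{equation}\label{rformula}
\lambda r_\lambda(\zeta)=i\int_0^\infty e^{i\lambda t}c(t,\zeta)\dd t,\qquad c(t,\zeta)=\int\widehat\chi(\mu)\cos(t|\zeta-\mu|)\dd\mu.
\end{equation}
Clearly $|c|\leq\|\chi\|$. In the region $|x|<t$, the kernel of $\cos(t|D|)$ is a constant multiple of $t(t^2-|x|^2)^{-(d+1)/2}$, the constant being zero for odd $d$. For large $t$ this region contains $\supp\chi$. Hence $|c(t,\zeta)|\leq C(1+t)^{-d}$ uniformly in $\zeta$. Since $d\geq2$, formula \eqref{rformula} extends to real $\lambda\neq0$ and gives \eqref{rbound}.

Now fix $\zeta$ and $t$, and let $\lambda\to\pm\infty$. For fixed $w$ we have $|\lambda\theta+w|=|\lambda+\theta\cdot w|+o(1)$, so
$$
e^{i\lambda t}c(t,\lambda\theta+\zeta)=\tfrac12\chi(t\theta)e^{-it\theta\cdot\zeta}+\tfrac12e^{2i\lambda t}\chi(-t\theta)e^{it\theta\cdot\zeta}+o(1).
$$
By dominated convergence and the Riemann--Lebesgue lemma,
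$$
\lambda r_\lambda(\lambda\theta+\zeta)\to\frac i2\int_0^\infty\chi(t\theta)e^{-it\theta\cdot\zeta}\dd t.
$$
The expression on the left of \eqref{eikonal} equals $\int e^{ix\cdot\zeta}\lambda r_\lambda(\lambda\theta+\zeta)\widehat p(\zeta)\dd\zeta$. By \eqref{rbound} and $\widehat p\in L^1$, it converges uniformly to $\frac i2\int_0^\infty\chi(t\theta)p(x-t\theta)\dd t$. Finally, $\chi(t\theta)=1$ when both $x$ and $x-t\theta$ lie in $\ov\Omega$.
\end{proof}

For $q,q'\in\R^d$ and $f_1,\dots,f_n\in A$ supported in $\ov\Omega$, define
$$
b_n(\lambda,q,q')[f_1,\dots,f_n]=(-1)^{n-1}\int e^{-iq'\cdot x}\,f_1G_\lambda f_2\cdots G_\lambda\big(f_ne^{iq\cdot}\big)\dd x.
$$

\begin{lemma}\label{born}
For $\Imm\lambda\geq0$, $\lambda\neq0$,
\begin{equation}\label{bbound}
\big|b_n(\lambda,q,q')[f_1,\dots,f_n]\big|\leq\Big(\frac{C_0}{|\lambda|}\Big)^{n-1}\big(|\widehat f_1|*\dots*|\widehat f_n|\big)(q'-q).
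\end{equation}
\end{lemma}

\begin{proof}
Put $u_n=f_ne^{iq\cdot}$ and $u_j=f_j\,r_\lambda(D)u_{j+1}$ for $j<n$. Then $b_n=\pm\widehat u_1(q')$. We have $|\widehat u_n|=|\widehat f_n(\cdot-q)|$, and \eqref{rbound} gives $|\widehat u_j|\leq C_0|\lambda|^{-1}|\widehat f_j|*|\widehat u_{j+1}|$.
\end{proof}

By \eqref{rbound}, the Neumann series for $(I+G_\lambda V)^{-1}$ converges on $L^2(\Omega)$ when $|\lambda|>C_0\|V\|$. With $\lambda,\theta,\omega$ as in \eqref{param}, let
$$
B_n[f_1,\dots,f_n](\xi)=b_n(\lambda,\lambda\theta,\lambda\omega)[f_1,\dots,f_n].
$$
Then $B_1[f]=\widehat f$, and $\mc A(V)=\sum_{n\geq1}B_n[V,\dots,V]$ for $|\xi|>2C_0\|V\|$. Lemma \ref{born} becomes
\begin{equation}\label{Bbound}
\big|B_n[f_1,\dots,f_n](\xi)\big|\leq\Big(\frac{2C_0}{|\xi|}\Big)^{n-1}\big(|\widehat f_1|*\dots*|\widehat f_n|\big)(\xi).
\end{equation}

\begin{lemma}\label{fredholm}
Let $\Lambda\geq20C_0M$. The map $\mc A$ is smooth from $\{V\in E\mid\|V\|<10M\}$ to $F_\Lambda$. For $\|V\|\leq M$, its derivative $L_V$ satisfies
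\begin{equation}\label{Lbound}
\|L_Vh-\widehat h\|_{>r}\leq\frac{\Lambda}{4r}\|h\|,\qquad r\geq\Lambda.
\end{equation}
Furthermore:
\begin{itemize}
\item[(i)] $L_V:E\to F_\Lambda$ has closed range and finite-dimensional kernel;
\item[(ii)] if $\|V_j\|\leq M$ and $\mc A(V_j)$ converges in $F_\Lambda$, then $(V_j)$ has a subsequence that converges in $E$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{Bbound}, the multilinear map $B_n:E^n\to F_r$ has norm at most $(2C_0/r)^{n-1}$. This gives smoothness. It also gives \eqref{Lbound}, because $\sum_{n\geq2}n10^{1-n}<\frac14$.

Let $Ph$ be the restriction of $\widehat h$ to $\{|\xi|<\Lambda\}$. Since $|\widehat h|+|\nabla\widehat h|\leq C\|h\|$ for $h\in E$, the map $P:E\to L^1$ is compact. Taking $r=\Lambda$ in \eqref{Lbound}, we find
$$
\tfrac34\|h\|\leq\|L_Vh\|_{>\Lambda}+\|Ph\|_{L^1}.
$$
Integrating $L_V$ along the segment between two potentials $V,V'$ of norm at most $M$ gives in the same way
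$$
\tfrac34\|V-V'\|\leq\|\mc A(V)-\mc A(V')\|_{>\Lambda}+\|P(V-V')\|_{L^1}.
$$
These two inequalities and the compactness of $P$ imply (i) and (ii), respectively.
\end{proof}

\subsection{The structure of the second Born term}
For $p,h\in E$ let
$$
Q_ph=B_2[p,h]+B_2[h,p].
$$
We examine $Q_p$ on functions that concentrate at a point $x_0\in\partial\Omega$. Let $\mathbf n=x_0/R$ be the outer normal there. For $\eps>0$ put
$$
h_\eps(x)=h\Big(\frac{x-x_0}\eps\Big),\qquad (T_\eps u)(\xi)=\eps^{-d}e^{ix_0\cdot\xi/\eps}\,u(\xi/\eps).
$$
The map $T_\eps$ is an isometry of $L^1$, and $T_\eps\widehat f$ is the Fourier transform of $y\mapsto f(x_0+\eps y)$. For $0\leq\kappa\in L^1$ and $\kappa_\eps=\eps^{-d}\kappa(\cdot/\eps)$ we have
\begin{equation}\label{scaling}
\big|T_\eps(\kappa*|\widehat{h_\eps}|)\big|=\kappa_\eps*|\widehat h|.
\end{equation}
Let $\mc D$ be the space of real $C_c^\infty$ functions on the open half-space $\{y\cdot\mathbf n<0\}$. If $h\in\mc D$, then $h_\eps\in E$ for small $\eps$.

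Define
\begin{equation}\label{symbol}
\sigma(\xi)=\frac1{2i\lambda(\xi)}\Big(\int_0^\infty p\big(x_0-t\theta(\xi)\big)\dd t+\int_0^\infty p\big(x_0+t\omega(\xi)\big)\dd t\Big).
\end{equation}

\begin{lemma}\label{limit}
For $h\in\mc D$ and $\delta>0$, we have $\|\eps^{-1}T_\eps Q_ph_\eps-\sigma\widehat h\|_{>\delta}\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Fix $\xi$ and write $\theta=\theta(\xi)$, $\omega=\omega(\xi)$ and $\lambda=\lambda(\xi)/\eps$. These are the parameters \eqref{param} of $\xi/\eps$. Changing variables,
$$
\eps^{-1}T_\eps B_2[h_\eps,p](\xi)=-\frac1{\lambda(\xi)}\int h(y)e^{-iy\cdot\xi}\Big[\lambda e^{-i\lambda\theta\cdot x}G_\lambda\big(pe^{i\lambda\theta\cdot}\big)(x)\Big]_{x=x_0+\eps y}\dd y.
$$
By \eqref{eikonal}, this tends to $\widehat h(\xi)$ times the first term of \eqref{symbol}. The kernel of $G_\lambda$ is symmetric, so $B_2[p,h_\eps]$ is given by the same formula with $-\omega$ in place of $\theta$. It produces the second term. This proves convergence almost everywhere.

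By \eqref{Bbound} and \eqref{scaling},
$$
|\eps^{-1}T_\eps Q_ph_\eps|\leq4C_0|\xi|^{-1}\,\kappa_\eps*|\widehat h|,\qquad\kappa=|\widehat p|.
$$
The right side converges pointwise and in $L^1(\{|\xi|>\delta\})$. The generalized dominated convergence theorem now applies.
\end{proof}

\begin{lemma}\label{rays}
Let $p\in E\setminus\{0\}$. There is a nonempty open set $\Gamma_p\subset\partial\Omega$ such that, for every $x_0\in\Gamma_p$, the function $\sigma$ vanishes in a conic neighborhood of $\mathbf n$ and is nonzero on some open set.
\end{lemma}

\begin{proof}
Let $\Gamma=\{x\in\partial\Omega\mid x\cdot\theta_0<0\}$, where in case (B) we choose $\theta_0$ arbitrarily. Let $x_0\in\Gamma$. In both cases $\theta(\mathbf n)\cdot\mathbf n<0<\omega(\mathbf n)\cdot\mathbf n$. So for $\xi$ in a conic neighborhood of $\mathbf n$, both rays in \eqref{symbol} miss $\Omega$, and $\sigma(\xi)=0$.

Put $I(y,\omega)=\int_0^\infty p(y+t\omega)\dd t$, a continuous function. In case (B) the two integrals in \eqref{symbol} are equal. In case (F) the first one vanishes. Thus $\sigma(\xi)$ is a nonzero multiple of $I(x_0,\omega(\xi))$. The values $\omega(\xi)$ are dense in $S^{d-1}$. It therefore suffices to show that $I$ does not vanish identically on $\Gamma\times S^{d-1}$.

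This is a known uniqueness property of the divergent beam transform, cf.\ \cite{hssw}, and we include a proof. Suppose that $I=0$ on $\Gamma\times S^{d-1}$, and let $|y+2R\theta_0|<R$. A ray from $y$ that meets $\Omega$ enters it at a point $x$ with $x\cdot y\geq R^2$, and such a point lies in $\Gamma$. Hence $I(y,\cdot)=0$. For any polynomial $Y$, the function
$$
\int_{S^{d-1}}Y(\omega)I(y,\omega)\dd\omega=\int p(x)\,Y\Big(\frac{x-y}{|x-y|}\Big)\frac{dx}{|x-y|^{d-1}}
$$
is real analytic on the connected set $\{|y|>R\}$ and vanishes on an open subset. So $I(y,\cdot)=0$ for all $|y|>R$. All line integrals of $p$ then vanish, and $p=0$.
\end{proof}

The next lemma is the Wiener--Hopf obstruction.

\begin{lemma}\label{halfspace}
Let $f_j\in A$ vanish on $\{y\cdot\mathbf n>0\}$. Suppose that
$$
\sup_j\|\widehat f_j\|_{>u}\leq Cu^{-2}\quad(0<u\leq1),\qquad \lim_{j\to\infty}\|\widehat f_j-w\|_{>\delta}=0\quad(\delta>0).
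$$
If $w$ vanishes in a conic neighborhood of $\mathbf n$, then $w=0$ almost everywhere.
\end{lemma}

\begin{proof}
Let $m(\xi)=(e^{i\mathbf n\cdot\xi}-1)^3$. It is bounded, and $|m(\xi)|\leq|\xi|^3$. Summing over dyadic shells gives $\int_{|\xi|<\delta}|m\widehat f_j|\leq C\delta$ for $\delta\leq1$, and the same bound holds for $w$. Hence $m\widehat f_j\to mw$ in $L^1(\R^d)$.

The inverse Fourier transform of $m\widehat f_j$ is a linear combination of $f_j(y+l\mathbf n)$, $0\leq l\leq3$, so it vanishes on $\{y\cdot\mathbf n>0\}$. The same is then true of the inverse Fourier transform of $mw$.

Write $\xi=\xi'+s\mathbf n$ with $\xi'\perp\mathbf n$. For each $t>0$, the integrable function
$$
\xi'\mapsto\int e^{ist}(mw)(\xi'+s\mathbf n)\dd s
$$
has zero Fourier transform, so it vanishes almost everywhere. Take $t$ rational and then use continuity in $t$. We find that, for almost every $\xi'$, the function $s\mapsto(mw)(\xi'+s\mathbf n)$ belongs to the Hardy space $H^1$ of a half-plane. It vanishes for large $s$, so it is zero by the theorem of F.\ and M.\ Riesz. Since $m\neq0$ almost everywhere, $w=0$.
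\end{proof}

\begin{proposition}\label{key}
Let $\Lambda\geq20C_0M$, $\|V\|\leq M$ and $p\in E\setminus\{0\}$. Let $K:E\to F_\Lambda$ be linear, and suppose that for some $0\leq\kappa\in L^1$
\begin{equation}\label{Khyp}
|Kh-Q_ph|(\xi)\leq|\xi|^{-2}(\kappa*|\widehat h|)(\xi),\qquad |\xi|>\Lambda,\ h\in E.
\end{equation}
Then there are subspaces $H\subset E$ of every finite dimension such that $Kh\notin L_VE$ for all $h\in H\setminus\{0\}$.
\end{proposition}

\begin{proof}
Choose $x_0\in\Gamma_p$ and let $H_0\subset\mc D$ be any finite-dimensional subspace. We show that $H=\{h_\eps\mid h\in H_0\}$ has the required property for small $\eps$.

Let $h\in H_0$. By \eqref{Bbound} and \eqref{Khyp}, $|Kh_\eps|\leq|\xi|^{-1}\kappa'*|\widehat{h_\eps}|$ on $\{|\xi|>\Lambda\}$, where $\kappa'=4C_0|\widehat p|+\kappa/\Lambda$. Since $|\xi|^{-1}$ is locally integrable, \eqref{scaling} gives
\begin{equation}\label{Ksize}
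\|Kh_\eps\|_{>\Lambda}\leq\eps\,\|\kappa'\|_{L^1}\sup_\zeta\int\frac{|\widehat h(\xi-\zeta)|}{|\xi|}\dd\xi\leq C\eps.
\end{equation}
Also, \eqref{Khyp} gives $\|\eps^{-1}T_\eps(K-Q_p)h_\eps\|_{>\delta}\leq C\eps\delta^{-2}$ once $\eps\Lambda<\delta$. So by Lemma \ref{limit},
\begin{equation}\label{Klimit}
\|\eps^{-1}T_\eps Kh_\eps-\sigma\widehat h\|_{>\delta}\to0\qquad\text{for every }\delta>0.
\end{equation}
Both \eqref{Ksize} and \eqref{Klimit} are uniform on the unit sphere of $H_0$.

Suppose that, along a sequence $\eps\to0$, there are unit vectors $h^\eps\in H_0$ with $K(h^\eps)_\eps\in L_VE$. We may assume that $h^\eps\to h\neq0$. The range of $L_V$ is closed, so by \eqref{Ksize} there are $g_\eps\in E$ with
$$
L_Vg_\eps=\eps^{-1}K(h^\eps)_\eps,\qquad\|g_\eps\|\leq C.
$$
By \eqref{Lbound}, $\|L_Vg_\eps-\widehat g_\eps\|_{>\delta/\eps}\leq C\eps/\delta$. Together with \eqref{Klimit}, this shows that $\|T_\eps\widehat g_\eps-\sigma\widehat h\|_{>\delta}\to0$.

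The functions $g_\eps(x_0+\eps y)$ are bounded in $A$ and vanish for $y\cdot\mathbf n>0$. Their Fourier transforms are $T_\eps\widehat g_\eps$. Lemmas \ref{rays} and \ref{halfspace} therefore give $\sigma\widehat h=0$ almost everywhere. This is impossible, because $\widehat h$ is a nonzero real analytic function and $\sigma\neq0$ on an open set.
\end{proof}

\subsection{A transversality lemma}
We now turn Proposition \ref{key} into a local estimate on zero sets.

\begin{lemma}\label{transversal}
Let $\mc G$ be a $C^1$ map from a neighborhood of $(V_0,p_0)\in E\times E$ to a Banach space. Let $K=\partial_V\mc G$ and $L=\partial_p\mc G$ at $(V_0,p_0)$. Assume that $L$ has closed range and a kernel of finite dimension $N$. Assume also that $H\subset E$ is a finite-dimensional subspace with $Kh\notin LE$ for all $h\in H\setminus\{0\}$.

Let $D\subset E$ be a dense subspace. Then there are a subspace $H'\subset D$ with $\dim H'=\dim H$, a bounded linear map $\Pi:E\to\R^N$, and a closed bounded neighborhood $\mc U$ of $(V_0,p_0)$ with the following property. For any two zeros $(V,p),(V',p')\in\mc U$ of $\mc G$ and any $h\in H'$,
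\begin{equation}\label{twozeros}
\|h\|+\|p-p'\|\leq C\big(\|V-V'-h\|+|\Pi(p-p')|\big).
\end{equation}
\end{lemma}

\begin{proof}
Choose $\Pi$ injective on $\ker L$. The map $g\mapsto(Lg,\Pi g)$ is bounded below. Hence $(h,g)\mapsto(Kh+Lg,\Pi g)$ has closed range on $H\times E$, and it is injective by the assumption on $H$. It follows that
$$
\|h\|+\|g\|\leq C_1\big(\|Kh+Lg\|+|\Pi g|\big).
$$
This inequality survives, with a larger $C_1$, a small perturbation of a basis of $H$. So it holds on $H'\times E$ for some $H'\subset D$ of the same dimension.

If $\mc U$ is a small enough closed ball, any two zeros in $\mc U$ satisfy
$$
\|K(V-V')+L(p-p')\|\leq\frac1{2C_1}\big(\|V-V'\|+\|p-p'\|\big).
$$
Write $V-V'=h+e$ and $g=p-p'$. Combining the two inequalities,
$$
\|h\|+\|g\|\leq\tfrac12\big(\|h\|+\|e\|+\|g\|\big)+C_1\big(\|K\|\,\|e\|+|\Pi g|\big),
$$
which gives \eqref{twozeros}.
\end{proof}

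\subsection{Proofs of the main statements}
We prove Theorem \ref{families} first. Then come Theorem \ref{hull} and Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{families}]
Define
$$
\mc G_0(V,p)=L_Vp,\qquad\mc G_1(V,p)=\mc A(V+p)-\mc A(V).
$$
Call $V$ \emph{exceptional} if there are $p\in E\setminus\{0\}$ and $s\in\{0,1\}$ such that $\mc G_s(V,p)$ vanishes almost everywhere outside some ball.

\medskip\noindent\emph{Step 1: a potential that is not exceptional is stably determined.}
Such a $V$ is clearly determined. Let $M>\|V\|$ and $\Lambda\geq20C_0M$. We prove \eqref{stab} with one constant for all potentials in a neighborhood of $V$.

If this fails, there are $V_j\to V$ and $V_j'$ with $\|V'_j\|\leq M$ such that
\begin{equation}\label{badseq}
\|\mc A(V_j)-\mc A(V_j')\|_{>\Lambda}<j^{-1}\|V_j-V_j'\|.
\end{equation}
By Lemma \ref{fredholm}(ii), a subsequence of $(V_j')$ converges to some $V'$, and $\mc A(V')=\mc A(V)$ in $F_\Lambda$. Since $V$ is not exceptional, $V'=V$. For the same reason $L_V$ is injective, so it is bounded below by Lemma \ref{fredholm}(i). As $\mc A$ is $C^1$, this contradicts \eqref{badseq}.

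\medskip\noindent\emph{Step 2: covering the exceptional set.}
Let $\Lambda\geq1$ be an integer, $M=\Lambda/(20C_0)$ and $s\in\{0,1\}$. Let $Z_{s,\Lambda}$ be the zero set of $\mc G_s$, viewed as a map into $F_\Lambda$, on the open set
$$
\{(V,p)\in E\times E\mid p\neq0,\ \|V\|<M,\ \|V+p\|<M\}.
$$
Every exceptional potential is the first component of a point of some $Z_{s,\Lambda}$.

At a point $(V,p)\in Z_{s,\Lambda}$ we have $\partial_p\mc G_s=L_{V+sp}$. The other partial derivative $K=\partial_V\mc G_s$ is $d^2\mc A(V)[p,\cdot]$ if $s=0$, and $L_{V+p}-L_V$ if $s=1$. In both cases $B_1$ contributes nothing to $K$, and $B_2$ contributes exactly $Q_p$.

By \eqref{Bbound}, the contribution of $B_n$, $n\geq3$, to $Kh$ is at most
$$
(2C_0/|\xi|)^{n-1}\,\kappa_n*|\widehat h|,\qquad\text{with }\|\kappa_n\|_{L^1}\leq2n^2M^{n-1}.
$$
So \eqref{Khyp} holds with $\kappa=\Lambda^2\sum_{n\geq3}(2C_0/\Lambda)^{n-1}\kappa_n\in L^1$.

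Let $N=\dim\ker L_{V+sp}$. Proposition \ref{key}, applied with the potential $V+sp$, provides a subspace $H$ of dimension $N+k+1$ to which Lemma \ref{transversal} applies.

Fix a dense subspace $D\subset E$. Since $E\times E$ is separable, countably many of the resulting neighborhoods $\mc U$ cover all the sets $Z_{s,\Lambda}$. To each of them we associate the set
$$
\mc N=\{V\in E\mid (V+\phi(t),p)\in\mc U\cap Z_{s,\Lambda}\text{ for some }t\in[0,1]^k,\ p\in E\}.
$$
By Step 1, these countably many sets cover the set described in the theorem. They have two properties.

First, $\mc N$ is closed. Let $V_j\in\mc N$ converge, with associated $(t_j,p_j)$. After passing to a subsequence, $t_j$ and $\Pi p_j$ converge. Then \eqref{twozeros} with $h=0$ shows that $(p_j)$ is Cauchy, so the limit of $V_j$ lies in $\mc N$.

Second, $\mc N$ meets each coset $V+H'$ in a Lebesgue null set. Indeed, let $V+h$ and $V+h'$ lie in $\mc N$, with associated $(t,p)$ and $(t',p')$. Applying \eqref{twozeros} with the vector $h-h'\in H'$ gives
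$$
\|h-h'\|\leq C\big(|t-t'|+|\Pi p-\Pi p'|\big).
$$
So the intersection is a Lipschitz image of a subset of $\R^{k+N}$, while $\dim H'=N+k+1$.

\medskip\noindent\emph{Step 3: category and measure.}
For (a), take $D=X$. Then $\mc N\cap X$ is closed in $X$. It has empty interior, because it contains no open piece of a coset of $H'\subset X$.

For (b), let $\gamma$ be the Gaussian measure and take for $D$ its Cameron--Martin space. This space is dense because $\gamma$ has full support, and translations by its elements preserve $\gamma$-null sets \cite{bog}. By Fubini's theorem,
$$
\int_{H'}\gamma(\mc N-h)\dd h=\int_E\big|\{h\in H'\mid V+h\in\mc N\}\big|\dd\gamma(V)=0.
$$
Thus $\gamma(\mc N-h)=0$ for some $h\in H'$, and therefore $\gamma(\mc N)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hull}]
Choose $R$ so that $\supp V\subset\ov\Omega$. Put
$$
V_\tau=e^{\tau\nu\cdot x}V,\qquad \Sigma_\tau=\{\xi\in\R^d\mid|\xi\cdot\nu|>\tau^{-1/2}\}.
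$$
Let $\xi\in\Sigma_\tau$ and $\eta=\xi+i\tau\nu$. Then $|\Imm(\eta\cdot\eta)|=2\tau|\xi\cdot\nu|>\tau^{1/2}$, so $|\lambda|>\tau^{1/4}$, and the Born series converges when $\tau$ is large.

Both exponentials in \eqref{amp} equal $e^{-i\xi\cdot x}e^{\tau\nu\cdot x}$. We absorb the real exponentials into the first and last factors of $V$:
$$
\beta_V(\xi+i\tau\nu)=\widehat{V_{2\tau}}(2\xi)+\sum_{n\geq2}b_n(\lambda,-\xi,\xi)[V_\tau,V,\dots,V,V_\tau].
$$
Integrating \eqref{bbound} and summing over $n$, we obtain for large $\tau$
\begin{equation}\label{hull1}
2^d\int_{\Sigma_\tau}\big|\beta_V(\xi+i\tau\nu)-\widehat{V_{2\tau}}(2\xi)\big|\dd\xi\leq2C_0\tau^{-1/4}\|V_\tau\|^2.
\end{equation}
The map $z\mapsto e^{z\nu\cdot x}V$ is entire with values in $A$, and its norm depends only on the real part of $z$. By the three lines theorem,
\begin{equation}\label{hull2}
\|V_\tau\|^2\leq\|V\|\,\|V_{2\tau}\|.
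\end{equation}

Next, $V_{2\tau}=\chi V_{2\tau}$, so $|\widehat{V_{2\tau}}|\leq|\widehat\chi|*|\widehat{V_{2\tau}}|$. The integral of $|\widehat\chi|$ over any slab of width $\delta$ is at most $C\delta$. Therefore
\begin{equation}\label{hull3}
2^d\int_{\R^d\setminus\Sigma_\tau}|\widehat{V_{2\tau}}(2\xi)|\dd\xi\leq C\tau^{-1/2}\|V_{2\tau}\|.
\end{equation}
Combining \eqref{hull1}--\eqref{hull3},
\begin{equation}\label{hull4}
2^d\int_{\Sigma_\tau}|\beta_V(\xi+i\tau\nu)|\dd\xi=\big(1+O(\tau^{-1/4})\big)\|V_{2\tau}\|.
\end{equation}

It remains to show that $\tau^{-1}\log\|V_\tau\|$ tends to $\rho=\max_{\supp V}x\cdot\nu$. The lower bound follows from $\|V_\tau\|\geq\|V_\tau\|_{L^\infty}$. For the upper bound, take $\chi_\delta\in C_c^\infty$ equal to $1$ on $\supp V$ and supported in $\{x\cdot\nu<\rho+\delta\}$. Since $H^d\subset A$,
$$
\|V_\tau\|\leq\|V\|\,\|e^{\tau\nu\cdot x}\chi_\delta\|\leq C_\delta(1+\tau)^de^{\tau(\rho+\delta)}.
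$$
This proves \eqref{hullformula}.

The backscattering data on any interval determine $\beta_V$, and hence the support function of $\supp V$. If they vanished, we would have $\beta_V=0$, contradicting \eqref{hull4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (a) and (b) are Theorem \ref{families} with $k=0$ and $\phi=0$. For the last assertion, let $V'\in A$ be real and compactly supported, with the same backscattering data as $V\in E$. By Theorem \ref{hull}, either both potentials vanish or their supports have the same convex hull. In either case $V'\in E$. So $V'=V$ whenever $V$ is determined.
\end{proof}

\subsection{Proofs of Corollary \ref{opendense} and Theorem \ref{explicit}}

\begin{proof}[Proof of Corollary \ref{opendense}]
By Steps 2 and 3 in the proof of Theorem \ref{families}, the exceptional potentials form a meagre set. So the remaining ones are dense in $E$. By Step 1, each of them with norm less than $M$ has a neighborhood on which \eqref{stab} holds with a single constant.
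\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
Let $V=V_0+cU$, and suppose that $V+p$ has the same data, with $p\in E\setminus\{0\}$. Take $M$ larger than the norms of $V$ and $V+p$, and let $\Lambda=20C_0M$. Constants below may depend on $V$ and $p$.

For $|\xi|>\Lambda$, equality of the data reads
\begin{equation}\label{pequation}
-\widehat p=Q_pV+B_2[p,p]+\sum_{n\geq3}\big(B_n[V+p,\dots,V+p]-B_n[V,\dots,V]\big).
\end{equation}
By \eqref{Bbound}, $\|\widehat p\|_{>r}\leq C/r$ for $r\geq\Lambda$, and hence for all $r>0$. For nonnegative $u,v\in L^1$,
$$
\|u*v\|_{>r}\leq\|u\|_{>r/2}\|v\|_{L^1}+\|u\|_{L^1}\|v\|_{>r/2}.
$$
Using this in \eqref{Bbound} and \eqref{pequation}, we get for $r\geq\Lambda$ and $f\in E$
\begin{equation}\label{ptails}
\|\widehat p+Q_pV\|_{>r}\leq\frac C{r^2},\qquad\|Q_pf\|_{>r}\leq\frac Cr\Big(\|\widehat f\|_{>r/2}+\frac{\|f\|}r\Big).
\end{equation}

Put $\rho_j=1/j!$ and $W_j=V-c\rho_jh_j$. We have $\|\widehat{V_0}\|_{>r}\leq C/r$ and $\|\widehat{h_i}\|_{>r}\leq C\min\{1,(\eps_ir)^{-1}\}$. Therefore, for $j\geq3$,
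\begin{equation}\label{Wtails}
\|\widehat{W_j}\|_{>r}\leq C\Big(\rho_{j+1}+\frac1{\eps_{j-1}r}\Big).
\end{equation}
Note that $\rho_{j+1}$, $\eps_j$ and $\eps_j/\eps_{j-1}$ are all $o(\rho_j)$.

By the choice of $(x_j)$, some $x_0\in\Gamma_p$ equals $x_j$ for infinitely many $j$. We keep only these $j$. Then $h_j=h_{\eps_j}$, where $h=\varphi(\cdot+2\mathbf n)\in\mc D$. Define
$$
f_j(y)=-\frac{p(x_0+\eps_jy)}{c\,\eps_j\rho_j}.
$$
These functions vanish for $y\cdot\mathbf n>0$. We check the other hypotheses of Lemma \ref{halfspace}.

Taking $r=\delta/\eps_j$ in \eqref{ptails} and \eqref{Wtails} gives
$$
\|\widehat p+c\rho_jQ_ph_j\|_{>\delta/\eps_j}=o(\eps_j\rho_j).
$$
By Lemma \ref{limit}, $\|\widehat f_j-\sigma\widehat h\|_{>\delta}\to0$ for every $\delta>0$.

Now let $r=u/\eps_j$ with $0<u\leq1$. By \eqref{Wtails}, $\|\widehat V\|_{>r/2}\leq C\rho_j/u$. If $r\geq\Lambda$, then \eqref{ptails} gives
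$$
\|\widehat p\|_{>r}\leq C\eps_j\rho_ju^{-2}.
$$
If $r<\Lambda$, the same bound follows from $\|p\|\leq Cr^{-2}$. Hence $\|\widehat f_j\|_{>u}\leq Cu^{-2}$.

Lemmas \ref{rays} and \ref{halfspace} now give $\sigma\widehat h=0$ almost everywhere. As in the proof of Proposition \ref{key}, this is a contradiction.
\end{proof}

\end{document}
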